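\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Th}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Prop}[Lem]{Proposition}
\newcommand{\db}{\bar\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\VII}{\mathrm{VII}}
\newcommand{\pf}{\noindent{\it Proof}: }

\begin{document}
\title{Class $\VII_0$ surfaces without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the global spherical shell theorem to non-compact surfaces on which no group is assumed to act. Consider a minimal complex surface of bounded geometry, quasi-isometric to a line, which satisfies the natural analogues of $b_1=1$, $b_2^+=0$ and $b_2>0$. We prove that every sufficiently long slab contains a spherical shell separating the two ends. The case of infinite cyclic coverings gives a new proof of the global spherical shell conjecture.
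\end{abstract}

\maketitle
\tableofcontents

By a {\it surface} we mean a connected complex manifold of dimension $2$, compact or not. A {\it $(-1)$-curve} is a smooth rational curve of self-intersection $-1$.

\section{Introduction}

Let $S$ be a compact surface of class $\VII_0$, that is, minimal with $b_1=1$ and Kodaira dimension $-\infty$. Suppose that $b_2(S)>0$. Kato \cite{KA} built such surfaces from blown-up balls. His examples are those which contain a {\it global spherical shell} (GSS), a holomorphically embedded neighborhood of $S^3\subset\C^2$ with connected complement. After work of Enoki \cite{E} and Nakamura \cite{N1}, \cite{N2}, Dloussky, Oeljeklaus and Toma \cite{DOT} proved that $S$ has a GSS as soon as it carries $b_2(S)$ rational curves. Teleman settled the case $b_2=1$ and found a cycle of curves when $b_2=2$ \cite{T1}, \cite{T2}. A recent manuscript of OpenAI \cite{OAI}, reworked by Li \cite{Li}, produces the required curves in general. It thereby deduces from \cite{DOT} the GSS conjecture: every such $S$ contains a GSS.

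These are results on the infinite cyclic covering of $S$ together with its deck transformation.Kato's construction, however, makes sense for any two-sided sequence of blow-ups, periodic or not. We show that the classification holds at this level too.

A {\it cylinder} is a surface $Y$ with a complete Hermitian metric and a smooth proper surjection $t:Y\to\R$, the {\it height}, such that:
\begin{itemize}
\item the injectivity radius is positive, and the curvature, the complex structure and $dt$ are bounded with all their covariant derivatives;
\item the {\it slabs} $Y[a,b]:=t^{-1}([a,b])$ of length $b-a=1$ have uniformly bounded diameter in $Y$.
\end{itemize}
Thus $Y$ has bounded geometry and is quasi-isometric to $\R$. We say that $Y$ is {\it of class $\VII_0^+$} if it has no $(-1)$-curve and if, with $\|\cdot\|$ the $L^2$ norm,
\begin{itemize}
\item[(H1)] every closed $L^2$ $1$-form is exact;
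\item[(H2)] there is $C$ such that $\int_Y\eta\wedge\eta\le C\|\eta\|\,\|d\eta\|$ for all real $2$-forms $\eta$ with compact support;
\item[(H3)] there is $R_0$ such that every slab of length $R_0$ contains a $2$-cycle of non-zero self-intersection.
\end{itemize}
These conditions replace $b_1=1$, $b_2^+=0$ and $b_2>0$. They do not involve the complex structure, and they are invariant under oriented bi-Lipschitz diffeomorphisms.\\

{\bf Main Theorem:} {\it Let $Y$ be a cylinder of class $\VII_0^+$. There is $R$ such that every slab of length $R$ contains a spherical shell separating the two ends of $Y$. The shells can be chosen with their inner sides facing the same end.}\\

By the argument of \cite{KA}, the part of $Y$ between two disjoint shells of this kind is a blown-up ball with a ball removed. So $Y$ arises from a two-sided sequence of blow-ups. The cyclic covering of $S$ is a cylinder of class $\VII_0^+$, and therefore the Main Theorem contains the theorems of \cite{DOT} and \cite{OAI}. It also applies to every bounded complex structure without $(-1)$-curves on that covering, invariant or not (Corollary \ref{cor}).

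We use no result of \cite{OAI} or \cite{Li}, but we owe to \cite{OAI} the plan of the first half of the proof. This consists of a height with constant Laplacian, compactly supported classes obtained from Donaldson's theorem by a pigeonhole argument, and asymptotically trivial line bundles of positive weighted index, whose sections have a non-zero limit at one end. In \cite{OAI} the analysis rests on Taubes' Fourier--Laplace transform \cite{Ta}. The components of the resulting divisors are then shown to be compact and are counted, both by means of the deck transformation. Divisors of this kind had appeared in the work of Dloussky and Teleman \cite{DT}.

These tools are not available on a cylinder, and the compactness of the components is actually false there (Section \ref{sex}). We use the divisors instead to produce strictly plurisubharmonic (psh) functions, by the duality method of Buchdahl \cite{Bu} and Lamari \cite{La}. A Hartogs phenomenon follows, and with it holomorphic coordinates for the shell.

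One question is left open. Condition (H3) cannot be weakened to the non-vanishing of the intersection form (Section \ref{sex}). We do not know whether infinite rank is enough for the existence of one shell.\\

Section \ref{sprel} draws the first consequences of (H1)--(H3). In Section \ref{sdol} we compute the weighted Dolbeault cohomology of $Y$, and in Section \ref{sform} we exclude holomorphic $2$-forms on one end. Curves and psh functions are constructed in Section \ref{scurve}. They serve in Section \ref{shart} to solve $\db$ near the other end. Section \ref{sshell} contains the construction of the shells, and Section \ref{sex} treats compact surfaces and examples.

\section{Preliminaries}\label{sprel}

Until Section \ref{sex}, $Y$ is a cylinder of class $\VII_0^+$, with Hermitian form $\omega$ and canonical bundle $K$. Local elliptic estimates hold on $Y$ with uniform constants, and we use them freely. There is $\ell$ such that any two points of $\{t\le r-\ell\}$ can be joined in $\{t<r-1\}$, for every $r$. The same holds with $-t$ in place of $t$.

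Put $d^c=i(\db-\partial)$ and $Pu=\Lambda dd^cu$. We call $u$ {\it subharmonic} if $Pu\ge0$. Let $d^+$ be the self-dual part of $d$. For a real $1$-form $A$ with $(0,1)$-part $\alpha$, and real functions $u,v$, we have
\begin{equation}\label{dict}
d^+A=\db\alpha+\partial\bar\alpha+\tfrac12(\Lambda dA)\,\omega,\qquad
\alpha=\db(v+iu)\iff A=dv+d^cu .
\end{equation}

A {\it weight} is a Lipschitz function $w$ of $t$ with $|w'|\le\delta_0$. The constant $\delta_0>0$ will be decreased a finite number of times. The space $L^2_w$ has norm $\|\cdot\|_w=\|e^{-w}\cdot\|$. With $\langle t\rangle=\sqrt{1+t^2}$ we put $w_a=\frac13\delta_0\langle t-a\rangle$. Thus $L^2_{w_a}$ contains the bounded forms, and $L^2_{-w_a}$ consists of decaying forms. Summing the Poincar\'e inequality over slabs gives
\begin{equation}\label{poinc}
\inf_{c\in\C}\|v-c\|_{w_a}\le C\|dv\|_{w_a}.
\end{equation}
It also shows that $v$ tends in the mean to a constant at each end when $dv\in L^2_{-w_0}$.

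For any real sequence $(a_n)$, a subsequence of $(Y,t-a_n)$ converges in the smooth Cheeger--Gromov sense to a cylinder $(Y',t')$, called a {\it limit} of $Y$. This means that there are embeddings $\iota_n:Y'[-n,n]\to Y$ under which the metrics, the complex structures and the functions $t-a_n$ converge in $C^\infty_{loc}$. Local holomorphic charts may be chosen to converge as well. A limit of a limit is a limit.

By (H2), compactly supported self-dual forms satisfy
\begin{equation}\label{gap}
\|\eta\|\le C\|d\eta\|=C\|d^*\eta\|.
\end{equation}
Apply this to the real part of a $(2,0)$-form $\Phi$ multiplied by a cut-off function. For $\Phi$ square-integrable on $\{t\ge r\}$ we get, with $C$ independent of $r$,
\begin{equation}\label{endgap}
\|\Phi\|_{L^2(t\ge r+1)}\le C\big(\|\Phi\|_{L^2(Y[r,r+1])}+\|\db\Phi\|_{L^2(t\ge r)}\big).
\end{equation}

\begin{Lem}\label{Q}
The operator $d^+$ has a right inverse $Q$ with $\|Q\eta\|_w\le C\|\eta\|_w$ for all weights $w$. Every $1$-form $A\in L^2_w$ with $d^+A=0$ is exact.
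\end{Lem}

\pf By (\ref{gap}), $d^+d^*$ is invertible on self-dual $L^2$ forms. Put $Q=d^*(d^+d^*)^{-1}$. Let $\eta=d^+d^*\xi$ have compact support, let $w$ be bounded, and put $\zeta=e^{-w}\xi$. Then
$$\langle e^{-w}\eta,\zeta\rangle=\|d^*\zeta\|^2-\|\iota_{\nabla w}\zeta\|^2 .$$
For small $\delta_0$, (\ref{gap}) gives $\|\zeta\|+\|d^*\zeta\|\le C\|\eta\|_w$. The estimate for $Q$ follows, by truncation of $w$ and by density.

Let $\chi_n$ be equal to $1$ on $Y[-n,n]$ and to $0$ off $Y[-n-1,n+1]$, with uniformly bounded derivatives. Compactly supported $1$-forms satisfy $\|dB\|=\sqrt2\,\|d^+B\|$ by Stokes' formula. Applied to $\chi_nB$, this shows that an $L^2$ form $B$ with $d^+B=0$ is closed, hence exact by (H1). So the forms $\chi_nA-Qd^+(\chi_nA)$ are exact. They converge to $A$ in $L^2_w$, hence $A$ is exact. \qed

\begin{Lem}\label{neg}
Inequality {\rm(\ref{gap})} is equivalent to {\rm(H2)}. Every $x\in H^2_c(Y,\R)$ satisfies $x^2\le0$. If $x^2=0$, then $x$ is orthogonal to $H^2_c(Y,\R)$ and to $K$.
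\end{Lem}

\pf The construction of $Q$ used only (\ref{gap}). Let $\eta$ be real with compact support and put $A=Q\eta^+$. The form $A$ decays exponentially with its derivatives, and $\eta-dA$ is anti-self-dual. By Stokes' formula,
$$\int\eta\wedge\eta=2\int\eta\wedge dA-\|\eta-dA\|^2\le C\|\eta\|\,\|d\eta\|-\|\eta-dA\|^2 .$$
This gives the first two assertions. If $\eta$ is closed and $\int\eta\wedge\eta=0$, then $\eta=dA$, which is orthogonal to every bounded closed form. \qed\\

In particular, by the adjunction formula, $K\cdot C\ge0$ for every compact curve $C\subset Y$.

\begin{Lem}\label{lim}
Every limit $Y'$ of $Y$ is of class $\VII_0^+$.
\end{Lem}

\pf Conditions (H2) and (H3) concern compact subsets, so they pass to $Y'$. The normal bundle of a $(-1)$-curve has no cohomology. By the implicit function theorem, a $(-1)$-curve of $Y'$ would therefore persist in $Y$. Finally let $A$ be a closed $L^2$ $1$-form on $Y'$ and $\zeta$ a closed $3$-form with compact support. Cut off $A$ far away and transport it to $Y$. We get a form $B$ with $\|dB\|$ as small as we like. Since $B-Qd^+B$ is exact, $|\int A\wedge\zeta|\le C\|dB\|\,\|\zeta\|$. So $A$ is exact. \qed\\

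Periodicity will be replaced by the following {\it closing up}. Let $Y'$ be a limit along $a_n\to+\infty$ and $\Sigma$ a regular level of $t'$. For $m\gg n$, the hypersurfaces $\iota_n(\Sigma)$ and $\iota_m(\Sigma)$ bound a compact region of $Y$. Identifying them, we get a closed $4$-manifold $M=M_{n,m}$ which contains $\Sigma$. We interpolate the two metrics and the two complex structures in a thin collar of $\Sigma$. This makes $M$ an almost complex manifold, with canonical class $K_M$.

\begin{Lem}\label{close}
For $n$ large, $M$ is negative definite, and $b_2(M)\to\infty$ as $m\to\infty$. Every $2$-cycle of $\Sigma$ is trivial in $H_2(M,\mathbb Q)$.
\end{Lem}

\pf Fix $\rho$ large. For $n$ large, the $\rho$-neighborhood of $\Sigma$ in $M$ is $2$-bi-Lipschitz to an open subset of $Y'$, and $M\setminus\Sigma$ is $2$-bi-Lipschitz to an open subset of $Y$. Choose $\theta_1,\theta_2$ supported in these two sets, with $\theta_1^2+\theta_2^2=1$ and $|d\theta_j|\le C/\rho$. If $\eta$ is closed and self-dual on $M$, then (H2) gives
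$$\|\eta\|^2=\sum_j\int\theta_j\eta\wedge\theta_j\eta\le C\rho^{-1}\|\eta\|^2 .$$
So $\eta=0$ and $M$ is negative definite. Disjoint slabs provide orthogonal non-zero classes by (H3). A cycle in $\Sigma$ has square zero, so it is rationally trivial. \qed\\

Donaldson's theorem \cite{Do} states that the intersection form of a closed oriented smooth $4$-manifold, if definite, is diagonal over $\Z$, whatever the fundamental group. So $H^2(M,\Z)$ has a basis $(e_j)$ modulo torsion with $e_i\cdot e_j=-\delta_{ij}$. Each $K_M\cdot e_j$ is odd, and we choose the signs so that $K_M\cdot e_j\le-1$. In particular
\begin{equation}\label{K2}
K_M^2\le-b_2(M).
\end{equation}

\begin{Prop}\label{token}
For every $r$ there is a class $x\in H^2_c(Y,\Z)$, supported in $\{t>r\}$, with $K\cdot x\le x^2<0$.
\end{Prop}

\pf By Lemma \ref{close}, the $e_j$ restrict to torsion classes on $\Sigma$. Take $b_2(M)$ larger than the order of the torsion subgroup of $H^2(\Sigma,\Z)$. Then two of the partial sums $e_1+\dots+e_j$ have the same restriction. Their difference comes from $H^2_c(M\setminus\Sigma,\Z)$ and has the required properties. \qed

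\section{The Dolbeault complex of a cylinder}\label{sdol}

\begin{Lem}\label{liou}
A holomorphic function $f$ with bounded gradient on a cylinder is constant.
\end{Lem}

\pf Suppose not, so that $f$ is open. Let $D_a,D_b$ be closed discs containing $f(\{t=a\})$ and $f(\{t=b\})$. The boundary of the compact set $f(Y[a,b])$ lies in $D_a\cup D_b$, whose complement is connected. Hence $f(Y[a,b])\subset D_a\cup D_b$. The two discs meet, since a path in $Y[a,b]$ joins the two levels. Their radii can be taken bounded, so $f$ is bounded.

On each end, choose points $p_n$ at which $|f|$ tends to its upper limit at that end. In the limit along $t(p_n)$, $f$ converges to a holomorphic function whose modulus has a maximum, hence to a constant. So $a\to-\infty$ and $b\to+\infty$ can be chosen with both radii tending to $0$. Thus $f$ is constant. \qed

\begin{Lem}\label{korn}
Let $w,\tilde w$ be weights and let $f\in L^2_{\tilde w}$ be a function with $\db f\in L^2_w$. Then $\|df\|_w\le C\|\db f\|_w$, with $C$ independent of the weights.
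\end{Lem}

\pf Let $p(n)$ and $q(n)$ be the $L^2$ norms of $df$ and $\db f$ on $Y[n,n+1]$. We claim that there is $k$ such that, for all $f$ and $n$,
$$p(n)\le\tfrac1{10}\max_{|j|\le k}p(n+j)+k\max_{|j|\le k}q(n+j).$$
Otherwise we normalize counterexamples by $p(n)=1$ and subtract constants. They converge on a limit of $Y$ to a holomorphic function with bounded gradient. The convergence is strong in $W^{1,2}_{loc}$ by ellipticity, so this function is not constant. This contradicts Lemma \ref{liou}.

For small $\delta_0$, $p(n)$ grows more slowly than $10^{|n|/k}$. Iterating the claim then gives $p(n)\le C\sum_j10^{-|j|/k}q(n+j)$, and the lemma follows. \qed\\

After a cut-off, the lemma shows that a function in $L^2_{w_0}$ has a limit at any end on which $\db f\in L^2_{-w_0}$. In our applications the convergence is uniform, by elliptic estimates.

\begin{Prop}\label{coh}
For $w=w_a$, the Dolbeault complex of $(0,q)$-forms in $L^2_w$ has cohomology $H^0=\C$, $H^1=0$, $H^2=0$.
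\end{Prop}

\pf Lemma \ref{korn} and (\ref{poinc}) show that $H^0=\C$ and that $\db$ has closed range on functions. If $\varphi$ is a $(0,2)$-form, then $(Q(\varphi+\bar\varphi))^{0,1}$ is a primitive of $\varphi$ by (\ref{dict}). So $H^2=0$.

Let $\mathcal H$ be the space of $\db$-closed $(0,1)$-forms in $L^2_w$ which are orthogonal to the range of $\db$. By ellipticity their derivatives are in $L^2_w$. For $\alpha\in\mathcal H$ and a real $1$-form $A$, put $\lambda(A)=\mathrm{Re}\langle A^{0,1},\alpha\rangle_w$. By Lemma \ref{Q} and (\ref{poinc}), $\lambda(A)=0$ whenever $A\in L^2_w$ and $d^+A=0$. Define a real function $\phi_\alpha\in L^2_{-w}$ by
$$\int\phi_\alpha\,\rho=\lambda\big(Q(\rho\,\omega/2)\big),\qquad\rho\in L^2_w .$$
For $u\in C^\infty_c$ we have $d^+d^cu=(Pu)\omega/2$, so that $\int\phi_\alpha Pu=\lambda(d^cu)=0$. Thus $P^*\phi_\alpha=0$. The form $A=\alpha+\bar\alpha$ satisfies $d^+A=\rho\,\omega/2$ for some $\rho\in L^2_w$, whence $\|\alpha\|_w^2=\int\phi_\alpha\rho$. So the real linear map $\alpha\mapsto\phi_\alpha$ is injective.

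We conclude in the manner of Gauduchon \cite{Ga}. Let $\phi\in L^2_{-w}$ satisfy $P^*\phi=0$. Kato's inequality gives $P^*|\phi|\ge0$. Since $\phi$ is integrable, $\int|\phi|P\chi_n\to0$, so $P^*|\phi|=0$. By the strong maximum principle, $\phi$ vanishes nowhere or everywhere. Such functions therefore form a space of real dimension at most $1$. As $\mathcal H$ is a complex vector space, $\mathcal H=0$. \qed

\begin{Prop}\label{height}
The height can be chosen so that $Pt=1$.
\end{Prop}

\pf Put $A=Q(\omega/2)$. Then $A^{0,1}$ is $\db$-closed, so $A=dv+d^cu$ by Proposition \ref{coh}, and $Pu=1$. The norms $\|A\|_{w_a}$ are bounded independently of $a$. By Lemma \ref{korn}, $du$ is bounded, and so are its derivatives.

Let $\bar u(r)=\max_{t=r}u$. For small $\epsilon$, all the functions $u-\epsilon\langle t-r\rangle$ are subharmonic. Hence there is $R$ such that
$$\max\big(\bar u(r-R),\bar u(r+R)\big)\ge\bar u(r)+1\quad\text{for all }r.$$
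It follows that the sequence $\bar u(nR)$, $n\in\Z$, is monotone with steps of size at least $1$, or else tends to $+\infty$ in both directions. In the first case $u$ is a height, since its oscillation on unit slabs is bounded.

In the second case $e^{-\gamma u}$ is, for small $\gamma>0$, a positive superharmonic function tending to $0$ at both ends. Solve $P\phi=0$ on larger and larger slabs, with boundary values $0$ below and $1$ above. With this barrier we obtain a bounded solution on $Y$ with limits $0$ and $1$. Then $d^c\phi$ is bounded and $d^+d^c\phi=0$. By Lemma \ref{Q}, $\phi$ is the imaginary part of a holomorphic function with bounded gradient. This contradicts Lemma \ref{liou}. \qed\\

From now on $Pt=1$, on $Y$ and hence on its limits. We speak of the {\it upper} end $t\to+\infty$ and of the {\it lower} end $t\to-\infty$. As $t$ has no local maximum, each set $\{t>a\}$ is connected. We fix $0<\gamma\le\delta_0$ so small that
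\begin{equation}\label{barr}
Pe^{-\gamma t}\le-\tfrac\gamma2e^{-\gamma t},\qquad Pe^{\gamma t}\ge\gamma e^{\gamma t}.
\end{equation}

\begin{Lem}\label{max}
{\rm(i)} A subharmonic function $v$ on $\{t\ge a\}$ which tends to $-\infty$ at the upper end is identically $-\infty$ near that end.

{\rm(ii)} If $v$ is subharmonic and bounded above on $\{t\le a\}$, then $v\le\max_{t=a}v$.
\end{Lem}

\pf (i) Let $v\le C$ on $\{t=a\}$. The maximum principle gives $v\le-N+(N+C)e^{-\gamma(t-a)}$ for all large $N$. Let $N\to\infty$.

(ii) Apply the maximum principle to $v-\epsilon e^{-\gamma t}$ and let $\epsilon\to0$. \qed

\section{Vanishing of holomorphic $2$-forms}\label{sform}

A Hermitian holomorphic line bundle is {\it asymptotically trivial} on an end if it has there a smooth unit frame in which its Dolbeault operator is $\db+\alpha$, where $\alpha$ and all its derivatives are $O(e^{-\delta_0|t|})$.

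On a compact surface of class $\VII_0$ with $b_2>0$, twisted $2$-forms vanish because $K^2<0$ while $K\cdot C\ge0$ for all curves. We adapt this argument by closing up $Y$ together with a canonical divisor.

\begin{Th}\label{noform}
If $N$ is asymptotically trivial on the upper end, then $K\otimes N$ has no non-zero holomorphic $L^2$ section on $\{t>a\}$.
\end{Th}

\pf Let $\Phi$ be such a section and put $m(r)=\max_{t=r}\log|\Phi|$. We first show that, for large $r,r'$,
\begin{equation}\label{doub}
|m(r)-m(r')|\le C(1+|r-r'|).
\end{equation}
Choose $c$ so that $\log|\Phi|+(c-1)t$ is subharmonic near the upper end. By Lemma \ref{max}(i), the function $m(r)+cr$ cannot be non-increasing. By the maximum principle it is therefore non-decreasing for large $r$. On the other hand, apply (\ref{endgap}) in the frame of $N$. For large $r$ the term $\db\Phi=-\alpha\wedge\Phi$ is absorbed, and we get $m(r')\le C+\max_{[r,r+1]}m$ for $r'\ge r+2$. These two facts give (\ref{doub}).

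By (\ref{doub}), along any sequence $a_n\to+\infty$ the sections $e^{-m(a_n)}\Phi$ subconverge to a non-zero holomorphic $2$-form on a limit $Y'$. Let $\mathcal P$ be the set of pairs $(Y',D')$, where $D'$ is the divisor of such a form. This set is stable under translation of the height and under passage to limits, and every sequence in it has a convergent subsequence. In particular the areas of the divisors in unit slabs are uniformly bounded.

Distinct sheets of a divisor may merge in a limit. We now select a limit in which they do not. Fix a cut-off function $\chi\ge0$ on $\R$, equal to $1$ on a large interval around $0$, and put
$$\mathcal A'(r)=\int_{D'_{red}}\chi(t'-r)\,\omega',\qquad
\vartheta=\inf_{\mathcal P}\ \limsup_{r\to+\infty}\mathcal A'(r).$$
Let $\epsilon>0$ be such that $2\epsilon$ is less than Lelong's lower bound for the area of a curve in a unit ball centered on it. Choose $(Y',D')$ with $\limsup\mathcal A'<\vartheta+\epsilon$, and let $(Y'',D'')$ be a limit of it along some $b_n\to+\infty$. After translating $b_n$ we have $\mathcal A''(0)>\vartheta-\epsilon$.

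By Bishop's compactness theorem we may assume that the curves $D'_{red}$ converge along $b_n$ to an effective divisor $D^*$. It has the same support as $D''$, and
$$\int_{D^*}\chi(t'')\,\omega''=\lim\mathcal A'(b_n)<\mathcal A''(0)+2\epsilon .$$
Hence every component of $D''$ which meets $Y''[-1,1]$ has multiplicity $1$ in $D^*$.

Choose a regular level $\Sigma\subset Y''[-1,1]$ which avoids the singular points of $D''_{red}$ and is transverse to it. Near $\Sigma$, the curves $\iota_n^{-1}(D'_{red})$ are then graphs over $D''_{red}$ which converge smoothly to it, and the multiplicities agree. After a small isotopy of $\iota_n$ we have $\iota_n^{-1}(D')=D''$ near $\Sigma$.

Now close up $Y'$ along $\Sigma$. We interpolate the two complex structures so as to preserve the tangent planes of $D''$. We obtain $M$ and a cycle $D_M=\sum m_iC_i$, where the $C_i$ are closed irreducible pseudo-holomorphic curves, holomorphic off the collar. The class $K_M-[D_M]$ vanishes off the collar, so it is rationally trivial by Lemma \ref{close}.

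The adjunction formula gives $K_M\cdot C_i+C_i^2\ge-2$, with equality only for embedded spheres. As $M$ is negative definite, $K_M\cdot C_i<0$ forces $C_i$ to be an embedded sphere with $K_M\cdot C_i=C_i^2=-1$. Such a sphere must cross $\Sigma$, because $Y'$ has no $(-1)$-curve. Therefore
$$K_M^2=K_M\cdot D_M\ge-\mu,$$
where $\mu$ is the number of circles of $D''\cap\Sigma$, counted with multiplicities. This contradicts (\ref{K2}) when $b_2(M)>\mu$. \qed

\section{Existence of curves and of plurisubharmonic functions}\label{scurve}

\begin{Prop}\label{sec}
Let $x$ be a class as in Proposition \ref{token}, supported in $\{t>r\}$. There is a holomorphic line bundle $L$, asymptotically trivial on both ends, whose Chern class relative to its frames is $x$. It has a holomorphic section $s$ which tends to a non-zero constant at the upper end and to $0$ at the lower end. The divisor $E$ of $s$ is bounded above, and one of its connected components is non-compact and meets $\{t\ge r\}$.
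\end{Prop}

\pf Represent $x$ by a smooth line bundle with a unitary connection $\nabla$ which is trivialized off a compact subset of $\{t>r\}$. Let $\varphi$ be the $(0,2)$-part of its curvature and put $\alpha=-(Q(\varphi+\bar\varphi))^{0,1}$. Then $\nabla^{0,1}+\alpha$ is integrable and defines $L$.

Consider the operator $\db+\db^*$ of $L$, the adjoint being taken in $L^2_{w_0}$. It maps $(0,0)$- and $(0,2)$-forms to $(0,1)$-forms. For the trivial bundle it is Fredholm of index $1$, by Proposition \ref{coh}. The decaying term $\alpha$ is a compact perturbation. We use the relative index theorem \cite{GL}: if two operators of Dirac type agree off a compact set and one is Fredholm, so is the other, and the difference of their indices is the integral of the difference of their index densities. The index for $L$ is thus
$$1+\tfrac12(x^2-K\cdot x)\ge1 .$$
The kernel is the sum of the space of holomorphic sections of $L$ in $L^2_{w_0}$ and of a space conjugate to that of the holomorphic sections of $K\otimes L^{-1}$ in $L^2_{-w_0}$. The latter is zero by Theorem \ref{noform}. So $L$ has a section $s\ne0$ in $L^2_{w_0}$.

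In the frames, $\db s=-\alpha s\in L^2_{-w_0}$, so $s$ has limits $c_\pm$ at the two ends. By (\ref{barr}), $\log|s|-Ce^{-\gamma t}$ is subharmonic near the upper end for large $C$. Lemma \ref{max}(i) gives $c_+\ne0$, so $E$ is bounded above.

Let $E'$ be the part of $E$ carried by the finitely many connected components which meet $\{t\ge r\}$. Suppose that $E'$ is compact. The divisor $E-E'$ is disjoint from $E'$ and from the support of $x$. Hence $E'^2=E'\cdot x=x^2$, that is, $(x-E')^2=0$. Lemma \ref{neg} gives $K\cdot E'=K\cdot x<0$, which is impossible. So $E'$ is not compact, and consequently $c_-=0$. \qed

\begin{Prop}\label{psh}
On a neighborhood of any slab there is a psh function $\psi\le0$, locally integrable, with $dd^c\psi\ge\omega$. In particular, compact curves fill no open subset of $Y$.
\end{Prop}

\pf Let $W$ be a larger open slab. It is enough to prove that
$$\int T\wedge\omega\le C\sup|dd^cT|$$
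for all smooth $(1,1)$-forms $T\ge0$ with compact support in $W$. Indeed, the Hahn--Banach theorem then gives a measure $\psi$ with $\int\psi\,dd^cT\ge\int T\wedge\omega$ for all such $T$. Suppose on the contrary that $\int T_n\wedge\omega=1$ and that $dd^cT_n\to0$ uniformly.

Let $\rho$ be a smooth real function supported in a fixed compact set. Proposition \ref{coh} and Lemma \ref{korn}, applied to $(Q(\rho\,\omega/2))^{0,1}$, give $u$ with $Pu=\rho$ and $\|du\|_{-w_0}\le C\|\rho\|$. The functions $\Lambda T_n$ are bounded in $L^1$. Using first a properly supported parametrix of $P$, we can therefore solve $Pu_n=\Lambda T_n$ with $u_n$ bounded in $L^1_{loc}$ and $du_n$ bounded in $L^2_{-w_0}$ off a fixed compact set.

The form $T_n-dd^cu_n$ is primitive, hence anti-self-dual. By Stokes' formula,
$$\|T_n-dd^cu_n\|^2=-\int T_n\wedge T_n+2\int u_n\,dd^cT_n\le2\int u_n\,dd^cT_n\longrightarrow0 .$$
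A weak limit $u$ of the $u_n$ is thus psh on $Y$ and not constant. It is pluriharmonic off a compact set and has limits $c_\pm$ at the two ends.

Let $Z$ be a closed connected non-compact curve, bounded above. The maximum principle on $Z$ gives $u\le c_-$ on $Z$. By Propositions \ref{token} and \ref{sec} such curves reach arbitrary heights, so $c_+\le c_-$. But $\max_{t=r}u$ is non-decreasing in $r$, by Lemma \ref{max}(ii). It is therefore constant, and $u$ attains its maximum. Hence $u$ is constant, a contradiction.

The last assertion holds because $\psi=-\infty$ on every compact curve in its domain. \qed\\

The function $\log|s|$ is psh only up to the curvature of $L$. This error disappears in a suitable limit.

\begin{Prop}\label{sigma}
Some limit $Y'$ of $Y$ carries, near its lower end, a locally integrable psh function which tends to $-\infty$ at that end.
\end{Prop}

\pf For large $C$, $v=\log|s|+Ce^{\gamma t}$ is subharmonic near the lower end and tends to $-\infty$ there. By Lemma \ref{max}(ii), $\mu(r)=\max_{t=r}v$ is non-decreasing. Put $\Delta(r)=\mu(r)-\mu(r-\ell)$.

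We claim that $\liminf_{r\to-\infty}\Delta(r)>0$. If $\Delta(r_n)\to0$ with $r_n\to-\infty$, then $e^{-\mu(r_n)}s$ subconverges to a holomorphic function on the part $\{t'<0\}$ of a limit. Its modulus is at most $1$ and equals $1$ at a point of $\{t'=-\ell\}$. So it has modulus $1$ on $\{t'\le-\ell\}$. But $E$ meets every sufficiently low level, so this function has a zero on $\{t'=-\ell\}$. This proves the claim.

We may therefore choose $a_n\le-n$ with $\Delta(a_n)\le2\Delta(r)$ for all $r\le-n$. Put $\sigma_n=(v-\mu(a_n))/\Delta(a_n)$. For every integer $k\ge0$ we have $\sigma_n\le-k/2$ on $\{t\le a_n-k\ell\}$. The maximum of $\sigma_n$ on $\{t=a_n-\ell\}$ is $-1$. Moreover $dd^c\sigma_n\ge-\epsilon_n\omega$ on $\{t<a_n\}$, with $\epsilon_n\to0$. By the compactness theorem for psh functions, $\sigma_n$ subconverges in $L^1_{loc}$, on the component of $\{t'<0\}$ which contains $\{t'\le-\ell\}$, to the required function. \qed

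\section{A Hartogs phenomenon at the lower end}\label{shart}

\begin{Lem}\label{quasi}
Let $\Phi$ be a smooth $(2,0)$-form. On an open set where the $C^1$ norm of $\db\Phi$ is at most $\epsilon>0$, we have $dd^c\log(|\Phi|^2+\epsilon^2)\ge-C\omega$, with $C$ independent of $\Phi$ and $\epsilon$.
\end{Lem}

\pf Let $\xi$ be a unit vector of type $(1,0)$. Put $p=|\nabla_\xi\Phi|$, $q=|\nabla_{\bar\xi}\Phi|$ and $N=|\Phi|^2+\epsilon^2$. Up to a bounded term, the Levi form of $\log N$ at $\xi$ is at least
$$\frac{p^2+q^2}N-\frac{|\Phi|^2(p+q)^2}{N^2}\ \ge\ \frac{p^2\epsilon^2}{N^2}-\frac{2pq}N\ \ge\ -\frac{q^2}{\epsilon^2}.$$
The last term is bounded. \qed

\begin{Lem}\label{two}
Let $\sigma$ be psh near $Y[a,b]$, with $\sigma<\lambda$ on $\{t=a\}$, and put $G=\{\sigma>\lambda\}\cap Y[a,b]$. Let $\psi$ be given by Proposition \ref{psh}. If $v$ is smooth on $Y$ and $dd^cv\ge-\omega$ near $\overline G$, then $v+2\psi\le\max_{t=b}v$ almost everywhere on $G$.
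\end{Lem}

\pf For $\epsilon>0$ put
$$u_1=\sigma-\lambda+\epsilon\psi,\qquad u_2=v+2\psi-\max_{t=b}v-\epsilon .$$
Then $u_1<0$ near $\{t=a\}$ and $u_2<0$ near $\{t=b\}$. Let $\chi$ be smooth and convex on $\R$, zero on $(-\infty,0]$ and increasing on $[0,\infty)$. Near $\overline G$ the functions $\chi(u_j)$ are psh and bounded.

The current $\chi(u_1)\,dd^c\chi(u_2)$ on $\{a<t<b\}$ has compact support, contained in $\overline G$. Hence the positive Bedford--Taylor measure $dd^c\chi(u_1)\wedge dd^c\chi(u_2)$ has total mass zero \cite{BT}. By local regularization it is at least $\epsilon\chi'(u_1)\chi'(u_2)\,\omega^2$. So $\{u_1>0\}\cap\{u_2>0\}$ is a null set. Let $\epsilon\to0$. \qed

\begin{Prop}\label{solve}
Let $\sigma$ be a locally integrable psh function on $\{t<b+1\}$ which tends to $-\infty$ at the lower end. Let $\lambda$ be sufficiently negative and put $G=\{\sigma>\lambda\}\cap\{t\le b\}$. Consider open sets
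$$W\supset\overline G\cup\{t\ge b-3\},\qquad U\supset F:=\{t\le b-2\}\setminus\mathrm{int}\,G .$$
For every smooth $\db$-closed $(0,1)$-form $\alpha\in L^2_{w_0}(U)$, there is $h\in L^2_{w_0}(Y)$ with $\db h=\alpha$ on the interior of $Y\setminus W$.
\end{Prop}

\pf We first choose $\lambda$. For $p\in Y[b-2,b-1]$ take holomorphic coordinates $z$ centered at $p$, on a ball $\{|z|<3\rho\}\subset Y[b-3,b]$ of fixed small radius. Put $\sigma_p(z)=\inf_\theta\sigma(e^{i\theta}z)$. On each complex line through $p$, use the Riesz decomposition and the inequality $|z-\zeta|\ge\big||z|-|\zeta|\big|$, as in Cartan's minimum modulus lemma. Integrating over the lines, we get
$$\int_{\rho<|z|<2\rho}|\sigma_p|\le C\int_{|z|<3\rho}|\sigma|\le C' .$$
So, for $\lambda$ sufficiently negative, $G$ contains a union $\mathcal S_p$ of circles $\{e^{i\theta}z\}$ whose volume is bounded below independently of $p$. Now choose $a<b-3$ with $\sigma<\lambda$ on $\{t\le a\}$.

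Let $\chi$ be equal to $1$ near $F$ and supported in $U\cap\{t<b-1\}$. The support $X$ of $d\chi$ is compact and disjoint from $F$. Around the points $p$ of $X\cap\{t\le b-2\}$, the set $G$ contains balls of a fixed size, which we take as $\mathcal S_p$. We claim that every smooth $(2,0)$-form $\Phi$ with compact support in $Y$ satisfies
\begin{equation}\label{est}
\|\Phi\|_{L^2(X)}\le C\|\db\Phi\|_{L^2(W)} .
\end{equation}

Let $\epsilon$ be the norm on the right. Let $H$ be a parametrix of the Dolbeault complex over $Y[a-2,b+2]$, with compactly supported kernel close to the diagonal. Thus $1-\db H-H\db$ commutes with $\db$ and is smoothing over that slab \cite{AB}. We replace $\Phi$ by $\Phi-H\db\Phi$ and shrink $W$. This changes $\Phi$ by $O(\epsilon)$ in $L^2(X)$, and it allows us to assume that $\db\Phi$ is $O(\epsilon)$ in $L^2(W)$ and in $C^1$ on $W\cap Y[a-1,b+1]$. We may also assume $\epsilon>0$, by using any positive upper bound in its place.

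By Lemma \ref{quasi}, Lemma \ref{two} applies to a fixed positive multiple $v$ of $\log(|\Phi|^2+C\epsilon^2)$. By the sub-mean value inequality on circles, $v(p)$ is at most a constant plus the mean of $v$ over $\mathcal S_p$. Since $\psi$ is integrable, we obtain
\begin{equation}\label{hart}
\sup_{X\cup Y[b-2,b-1]}|\Phi|\le C\big(\max_{t=b}|\Phi|+\epsilon\big).
\end{equation}

It remains to see that $\max_{t=b}|\Phi|\le C\epsilon$. Otherwise there are forms $\Phi_n$ with $\max_{t=b}|\Phi_n|=1$ and $\epsilon_n\to0$. By (\ref{hart}) and (\ref{endgap}) they are bounded in $L^2$ on $\{t\ge b-2\}$. They subconverge, uniformly near $\{t=b\}$, to a non-zero holomorphic $L^2$ form on $\{t>b-2\}$. This contradicts Theorem \ref{noform} and proves (\ref{est}).

The form $\varphi=\db\chi\wedge\alpha$ is supported in $X$. By (\ref{est}), the linear form $\db\Phi|_W\mapsto\int\varphi\wedge\Phi$ is bounded on a subspace of $L^2(W)$. Hence $\varphi=\db\beta$ on $Y$ for some $\beta\in L^2$ which vanishes off $W$. By Proposition \ref{coh}, $\chi\alpha-\beta=\db h$ with $h\in L^2_{w_0}$. Since $Y\setminus W\subset F$, we are done. \qed

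\section{The spherical shells}\label{sshell}

Let $B\subset\C^2$ be the unit ball. A {\it contraction of the lower end} is a holomorphic map $z:\Omega\to B$ with the following properties:
\begin{itemize}
\item $\Omega\subset Y$ is open, bounded above and contains a neighborhood of the lower end;
\item $z$ tends to $0$ at that end and is biholomorphic over $B\setminus\{0\}$;
\item the sets $\{|z|\le\rho\}$, $\rho<1$, are closed in $Y$.
\end{itemize}
Each sphere $S_\rho=\{|z|=\rho\}$ then separates the two ends.

\begin{Th}\label{contr}
Suppose that $Y$ carries, near its lower end, a locally integrable psh function tending to $-\infty$. Then the lower end has a contraction.
\end{Th}

\pf Take $x,L,s,E$ as in Proposition \ref{sec}. The constructions of the first three steps take place below the support of $x$.

{\it Step 1: a first function.} In the lower frame of $L$ we have $\db s=-\alpha s$ and $\db\alpha=0$. Apply Proposition \ref{solve} with $U=\{t<b\}$ and $W=\{t>a\}$, where $a\ll b$. We get $h\in L^2_{w_0}$ with $\db h=\alpha$ near the lower end. By Lemma \ref{korn}, $h$ has a limit there. So $f=e^hs$ is holomorphic near the lower end and tends to $0$ there, and its divisor is $E$.

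{\it Step 2: a second function.} Lower $b$ so that $f$ is defined on $\{t<b+1\}$. Choose $c<b-5$ such that $E_{red}$ is smooth along $\{t=c\}$ and $c$ is a regular value of $t$ on it. Then $\Gamma=E_{red}\cap\{t=c\}$ is a finite union of circles $\Gamma_j$, with disjoint annular neighborhoods in $E_{red}$.

In the $j$-th annulus take a point $p_j$ with $c<t(p_j)<b-4$. Choose coordinates $(\zeta_j,\xi_j)$ at $p_j$ with $E_{red}=\{\xi_j=0\}$. Let $\theta_j$ be a product of cut-off functions in $\zeta_j$ and in $\xi_j$, equal to $1$ near $p_j$. We take the supports small and disjoint. For small $\epsilon$, the form $\db\big(\sum\theta_j/\zeta_j\big)$ extends smoothly across the poles on
$$U=\{t<b,\ |f|<2\epsilon\}.$$
Apply Proposition \ref{solve} to it, with $\sigma=\log|f|$, $\lambda=\log\epsilon$ and $W=\{t>b-4\}\cup\{|f|>\epsilon/2\}$. Subtracting the solution from $\sum\theta_j/\zeta_j$, we get a meromorphic function $g$ on $\{t<b-4,\ |f|<\epsilon/2\}$.

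The function $g$ is holomorphic near $\{t\le c\}$. It lies in $L^2_{w_0}$ near the lower end, so it has a limit there, which we normalize to be $0$. On the $j$-th annulus $g$ has a pole, so its zeros are isolated. Moving $c$ slightly, we may assume that $g\ne0$ on $\Gamma$. There are then small $\epsilon_1,\epsilon_2>0$ such that $|g|>\epsilon_2$ on $\{t=c,\ |f|\le\epsilon_1\}$.

{\it Step 3: filling in the end.} Let $U_0$ be the component of $\{t<c,\ |f|<\epsilon_1,\ |g|<\epsilon_2\}$ which contains a neighborhood of the lower end. The map $(f,g)$ sends $U_0$ into a bidisc $\mathbb D$. By Step 2 it is proper over $\mathbb D\setminus\{0\}$. By Proposition \ref{psh} it is generically finite. Its Stein factorization over $\mathbb D\setminus\{0\}$ gives a finite normal covering of $\mathbb D\setminus\{0\}$.

The branch curve extends across $0$ by the Remmert--Stein theorem. By the theorem of Grauert and Remmert \cite{GR}, a finite unramified covering of the complement of a curve in $\mathbb D$ extends uniquely to a finite normal covering of $\mathbb D$. So our covering extends to a finite map $V\to\mathbb D$ with $V$ normal. By Riemann's extension theorem, $(f,g)$ lifts to a holomorphic map $\varrho:U_0\to V$. By connectedness, $\varrho$ tends to a single point $v_0$ at the lower end.

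Let $V_0$ be a small neighborhood of $v_0$, and put $Z=\varrho^{-1}(v_0)$. The set $Z$ is analytic and closed in $Y$. Over $V_0\setminus\{v_0\}$ the map $\varrho$ is a proper modification of smooth surfaces. It is an isomorphism there, since $Y$ has no $(-1)$-curve. If $v_0$ is a smooth point, $\varrho$ gives the contraction.

Otherwise glue a resolution of $V_0$ to $Y\setminus Z$. We get a smooth surface $\tilde Y$ with a connected compact negative definite curve $N=\bigcup N_j$, such that $\tilde Y\setminus N=Y\setminus Z$.

{\it Step 4: the curve $N$ lies over a smooth point.} Every class in $H_2(\tilde Y,\mathbb Q)$ is the orthogonal sum of a combination of the $N_j$ and of a class coming from $Y\setminus Z$. So the conclusions of Lemma \ref{neg} on intersection numbers hold on $\tilde Y$.

The function $f$ is holomorphic near $N$. Hence $E$ extends to a compact effective divisor $\tilde E$ on $\tilde Y$. The frame $e^{-h}$ of $L$ is homotopic to its lower frame, so $\mathcal O(\tilde E)$ has Chern class $x$. It follows that $(\tilde E-x)^2=0$, and therefore
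$$K\cdot\tilde E\le\tilde E^2<0,\qquad\tilde E\cdot N_j=0\quad\text{for all }j.$$

Contract successively $(-1)$-curves contained in $\tilde E$ and in its images, until none is left. We obtain $\pi:\tilde Y\to Y_0$ and
$$\tilde E=\pi^*E_0+\sum k_i\mathcal E_i,$$
where the $\mathcal E_i$ are the total transforms of the contracted curves and $E_0\ge0$. By adjunction and Lemma \ref{neg}, $K\cdot E_0\ge0$. Now
$$0\le\tilde E^2-K\cdot\tilde E=E_0^2-K\cdot E_0-\sum k_i(k_i-1).$$
Thus $E_0^2=0$ and each $k_i$ is $0$ or $1$. The effective divisor $\mathcal E=\sum k_i\mathcal E_i$ is then numerically equivalent to $\tilde E$. In particular it is non-zero and $\mathcal E\cdot N_j=0$ for all $j$.

The support of $\mathcal E$ contains a $(-1)$-curve of $\tilde Y$. This curve meets $N$, because $Y$ has no $(-1)$-curve. Any $N_j$ which meets the support of $\mathcal E$ is contained in it, since $\mathcal E\cdot N_j=0$. As $N$ is connected, $\pi(N)$ is a single point of the smooth surface $Y_0$. Let $z$ be coordinates on a small ball around this point. The map $z\circ\pi$ extends by $0$ across $Z$ and is the required contraction. \qed\\

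Spherical shells are not stable under arbitrary deformations of their neighborhood. In our situation Theorem \ref{noform} makes them stable.

\begin{Prop}\label{stab}
Let $Y'$ be a limit of $Y$ along $(a_n)$, with a contraction $z:\Omega\to B$ of its lower end. For large $n$, $Y$ has a spherical shell close to $\iota_n(S_{1/4})$ which separates its ends and whose inner side faces the lower end.
\end{Prop}

\pf We identify large compact parts of $Y'$ with their images under $\iota_n$. The operator $\db$ is that of $Y$. Let $W_n\subset Y$ be the upper side of $S_{1/2}$, and put $X=\{0.7\le|z|\le0.8\}$. We claim that (\ref{est}) holds for $X$ and $W_n$, with a constant independent of large $n$.

Let $\epsilon=\|\db\Phi\|_{L^2(W_n)}$, and fix $r$ such that $\Omega\subset\{t'<r\}$. As before we may assume that $\db\Phi$ is $O(\epsilon)$ in $C^1$ between $S_{0.55}$ and the level $t'=r+3$. For large $n$ the function $|z|^2$ is uniformly strictly psh on $\{1/2\le|z|\le0.9\}$. Consider, on $\{0.55<|z|\le0.9\}$, the function
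$$\log(|\Phi|^2+C\epsilon^2)+C'\log(|z|^2-0.55^2).$$
By Lemma \ref{quasi}, for a fixed large $C'$ its Levi form is positive on the complex tangents to the spheres. So it attains its maximum on $S_{0.9}$. This bounds $|\Phi|$ on $\{0.6\le|z|\le0.9\}$ by a multiple of $\max_{S_{0.9}}|\Phi|+\epsilon$.

Suppose that the claim fails. Normalize counterexamples so that the maximum of $|\Phi|$ between $S_{0.9}$ and the level $t'=r+2$ is $1$. Then $\epsilon\to0$. By the bound just obtained and by (\ref{endgap}), they subconverge to a non-zero holomorphic $L^2$ form on the upper side of $S_{0.6}$ in $Y'$. That side is connected, so this contradicts Theorem \ref{noform} for $Y'$. The claim is proved.

Cut off $z$ at a depth which tends slowly to infinity, and transport it to a map $z_n$ on the lower side of $S_{0.9}$ in $Y$. Since $z$ is bounded, $\alpha_n=\db z_n$ tends to $0$ in $L^2_{w_{a_n}}$. Let $\chi$ be equal to $1$ below $S_{0.7}$ and to $0$ above $S_{0.8}$. By the claim, $\db\chi\wedge\alpha_n=\db\beta_n$, where $\beta_n$ vanishes off $W_n$ and $\|\beta_n\|\to0$.

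By Proposition \ref{coh}, Lemma \ref{korn} and (\ref{poinc}), $\chi\alpha_n-\beta_n=\db h_n$ with $\|h_n\|_{w_{a_n}}\to0$. The maps $z_n-h_n$ are holomorphic below $S_{1/2}$, and they converge smoothly to $z$ on $\{1/8\le|z|\le3/8\}$. For large $n$ they are embeddings there, and the preimage of the sphere of radius $1/4$ is the required shell. \qed\\

{\it Proof of the Main Theorem}: Suppose that there are slabs $Y[a_n-n,a_n+n]$ which contain no separating shell with inner side facing the lower end. Let $Y_1$ be a limit of $Y$ along $(a_n)$. By Lemma \ref{lim}, Proposition \ref{sigma} and Theorem \ref{contr}, some limit $Y'$ of $Y_1$ has a contraction of its lower end. By a diagonal argument, $Y'$ is a limit of $Y$ along a subsequence of $(a_n+b_n)$, for some $b_n$ with $|b_n|\le n/2$. Proposition \ref{stab} now gives shells in the above slabs, a contradiction. \qed

\section{Compact surfaces and examples}\label{sex}

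\begin{Cor}\label{cor}
Let $S$ be a compact surface of class $\VII_0$ with $b_2(S)>0$, and let $Y$ be its infinite cyclic covering.

{\rm(i)} Let $J$ be a complex structure on the oriented manifold $Y$ which is bounded with all its derivatives and has no $(-1)$-curve. Then $(Y,J)$ contains spherical shells separating its ends, whether or not $J$ is invariant.

{\rm(ii)} The surface $S$ contains a GSS.
\end{Cor}

\pf We recall from \cite{BHPV} that $b_2^+(S)=0$, $\chi(\mathcal O_S)=0$ and $K_S^2=-b_2(S)$. By adjunction $K_S\cdot C\ge0$ for every curve $C$. Hence $Y$, with its invariant complex structure, has no $(-1)$-curve. Cutting $S$ along a regular level of an equivariant height gives a slab of signature $-b_2(S)$. This proves (H3).

Let $\lambda\ne1$ be a unitary character of the deck group, and $L^\lambda$ the corresponding flat line bundle. We have $H^0(L^\lambda)=0$ by the maximum principle. A non-zero section of $K_S\otimes L^\lambda$ would give $K_S^2\ge0$, so $H^0(K_S\otimes L^\lambda)=0$. By Serre duality and Riemann--Roch, $H^1(L^\lambda)=0$ for all these $\lambda$.

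A closed $1$-form twisted by $\lambda$ is therefore cohomologous to a holomorphic one. The conjugate of the latter is $\db u$ for some twisted function $u$ with $\partial\db u=0$. The maximum principle for $|u|^2$ gives $u=0$. So the twisted Betti numbers $b_0$ and $b_1$ vanish. The index $b_0-b_1+b_2^+$ does not depend on $\lambda$, and it is $0$ for the trivial character. Hence the twisted $b_2^+$ vanishes for every unitary character.

Now take the Fourier transform with respect to the deck group. The vanishing of $b_1$ gives (H1). The vanishing of $b_2^+$ and the compactness of the circle of characters give (\ref{gap}), hence (H2) by Lemma \ref{neg}. For $J$ as in (i), average the metric under $J$. We get a cylinder which is bi-Lipschitz to $Y$, and the Main Theorem proves (i).

For the invariant structure, a shell of $Y$ projects to a GSS of the $n$-fold cyclic covering of $S$, if $n$ is large. By \cite{KA}, this covering has $n\,b_2(S)$ rational curves. So $S$ has at least $b_2(S)$ of them, and hence exactly $b_2(S)$ by \cite{N1}. The theorem of \cite{DOT} recalled in the introduction gives (ii). \qed\\

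We give two examples. The first one shows that the Main Theorem covers surfaces which do not come from compact ones. The maps
$$F_0(z_1,z_2)=(z_1z_2/4,\ z_2/2),\qquad F_1(z_1,z_2)=(z_2/2,\ z_1z_2/4)$$
lift to embeddings of $\overline B$ into the blow-up $\hat B$ of $B$ at $0$. For any sequence $(i_n)\in\{0,1\}^\Z$, let the $n$-th block be $\hat B$ minus the image of the lift of $F_{i_n}$. Glue the outer boundary of block $n-1$ to the inner boundary of block $n$ by this lift.

The maps $F_0$ and $F_1$ differ by a unitary map. So the resulting cylinders are all bi-Lipschitz to the one with $i_n\equiv0$, which covers a Kato surface. Each exceptional curve is blown up again, so they are all of class $\VII_0^+$. The self-intersection numbers of the curves record the distances between consecutive indices $n$ with $i_n=1$. When these distances are unbounded, $Y$ has no cocompact group of automorphisms. When there is a smallest $n$ with $i_n=1$, one exceptional curve passes through all the later centers, and it becomes a closed copy of $\C$ in $Y$. Components of this type are excluded in \cite{OAI} by means of the deck transformation.

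The second example concerns (H3). Let $Y=\{z_1z_2=z_3^2(z_3-1)\}\setminus\{0\}\subset\C^3$, with an asymptotically cylindrical metric. It has no compact curve, $b_1(Y)=0$, and its intersection form is negative of rank $1$. The cross-sections of its ends are lens spaces whose first homology groups have orders $2$ and $3$. So (H1) holds, and (H2) follows from \cite{APS}. Neither lens space bounds a rational homology ball, because $2$ and $3$ are not squares. A sphere separating the ends would therefore force $b_2(Y)\ge2$. Thus $Y$ contains no separating shell.

\end{document}
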